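\documentclass[12pt,fleqn]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\de}{\,{\rm d}}

\begin{document}

\title[Functions on Hilbert balls]{On spaces of continuous functions on nonseparable Hilbert balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B_H$ be the closed unit ball of a Hilbert space $H$, with the weak topology.
We prove that $C(B_H)$ is isomorphic to $C(L)$ for some zero-dimensional compact space $L$
if and only if $H$ is separable. This settles, in ZFC and for every uncountable density,
a problem of Avil\'es, Kalenda and Marciszewski.

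We also show that every Hilbert space has an equivalent norm whose ball $K$ does satisfy
$C(K)\simeq C(L)$ with $L$ zero-dimensional. This answers a question of Argyros and Arvanitakis.
\end{abstract}

\maketitle

\section{Introduction}

As usual, $C(K)$ stands for the Banach space of real continuous functions on a compact Hausdorff space $K$.
The isometric type of $C(K)$ determines $K$, but its isomorphic type need not determine even the dimension of $K$.
Indeed, Miljutin's theorem implies that for every metrizable $K$ there is a zero-dimensional $L$ with
$C(K)\simeq C(L)$; see \cite{AlK} or \cite{Pe68}.

Plebanek \cite{Pl13} proved that if $C(K)$ embeds into $C(L)$ by a positive operator then $K$ has a $\pi$-base
of sets whose closures are continuous images of closed subsets of $L$. In \cite{Pl15} he obtained the same
conclusion from an arbitrary surjective isomorphism. Such results do not control dimension, which can be raised
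by continuous maps. The first space $C(K)$ not isomorphic to any $C(L)$ with $L$ zero-dimensional is due to
Koszmider \cite{Ko04}; further examples are in \cite{Pl04}, \cite{AKo} and, under an additional axiom, in \cite{Pl20}.
These compacta are specially constructed, and none of them is a weakly compact subset of a Banach space.

This paper concerns the most familiar nonmetrizable weakly compact set, the unit ball $B_H$ of a nonseparable
Hilbert space. The following is Problem 6 of Avil\'es and Kalenda \cite{AK10} and Problem 1.4 of Avil\'es and
Marciszewski \cite{AM}.

\begin{problem}\label{in:1}
Let $H$ be a nonseparable Hilbert space. Is $C(B_H)$ isomorphic to $C(L)$ for some zero-dimensional compact $L$?
\end{problem}

Argyros and Arvanitakis \cite{AA} obtained such an isomorphism for a star-shaped weakly compact set containing a ball.
They asked the following, see also \cite[Problem 7]{AK10}.

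\begin{problem}\label{in:2}
Is there a nonseparable weakly compact convex set $K$ such that $C(K)\simeq C(L)$ for some zero-dimensional compact $L$?
\end{problem}

Our main result, Theorem \ref{main}, says that the answer to \ref{in:1} is negative for {\em every} nonseparable $H$,
including $\ell_2(\omega_1)$. The answer to \ref{in:2} is positive: by Theorem \ref{renorm} one can take for $K$
the ball of an equivalent norm on the same space $H$.

The closest earlier result is the theorem of \cite{AM} that there is no bounded linear extension operator
$C(rB_H)\to C(B_H)$ when $0<r<1$ and $H$ is nonseparable. The idea that a nonseparable ball remembers the distance
from a point to the sphere also underlies the fiber orders of \cite{AK09}, and our amalgamation of disjointly
supported vectors is related to the free set arguments of \cite{AM}. From \cite{Pl13} and \cite{Pl15} we take the
method of studying an operator $T$ through the atoms of the measures $T^*\delta_y$, and of passing to sets on which
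the variations of such measures are nearly constant.

The idea of the proof is as follows. The room left in the ball at a point $y$ can be measured by counting how many
copies of a tiny vector can be added to $y$. We show that a bounded operator cannot, in an asymptotic sense, send
$\delta_y$ to a measure charging points with less room. If $T:C(L)\to C(B_H)$ is an isomorphism then every $z\in L$
corresponds to a measure on the ball, and we can maximize the median room of that measure over a clopen set $C$.
For a typical point $y$ of the extremal measure, $T^*\delta_y$ charges $C$. As $C$ is clopen, this remains true when
$y$ is moved slightly inwards. Returning from $C$ to the ball, we reach points with less room than we started with.

Section 2 fixes the notation. Section 3 reduces the problem to a countable set of coordinates divided into layers.
Sections 4 and 5 describe the behaviour of $T^*\delta_y$ under small changes of $y$, and Section 6 contains the main
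theorem. The renorming is constructed in Section 7, which is independent of Sections 3--6.
The last section collects consequences and questions.

\section{Preliminaries}

Measures are Radon measures, spaces of measures carry the $weak^*$ topology, and $\mu(f)$ means $\int f\de\mu$.
We abbreviate `lower semicontinuous' to lsc. If $\vf\ge 0$ is a bounded lsc function, for instance the indicator of
an open set, then $\mu\mapsto|\mu|(\vf)$ is lsc.

We need Grothendieck's criterion for weak compactness, see \cite[Section 5.3]{AlK}: a bounded sequence $(\alpha_i)$ of
nonnegative measures on a compact space is uniformly countably additive provided $\sup_i\alpha_i(U_k)\to 0$ for every
sequence of pairwise disjoint open sets $U_k$.

For a set $\Gamma$ let
\[B=B(\Gamma)=\Big\{y\in\mathbb R^\Gamma:\ \|y\|:=\sum_\gamma|y_\gamma|\le 1\Big\},\]
with the product topology. Squaring the coordinates and keeping their signs is a homeomorphism from the ball of
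$\ell_2(\Gamma)$ onto $B$. For $A\sub\Gamma$ we write $y|A$ for the vector equal to $y$ on $A$ and to $0$ elsewhere,
and we treat $B(A)$ as a subset of $B$. Every measure $\mu$ on $B$ is concentrated on $B(A)$ for some countable $A$,
since $\sum_\gamma\int|y_\gamma|\de|\mu|<\infty$.

A function $f$ {\em depends on} $A$ if $f(y)=f(y|A)$ for all $y$. It is {\em cylindrical} if it is continuous and
depends on a finite set. Cylindrical functions are dense in $C(B)$. Composing them with cut-off functions gives two
facts about an open set $U$, which we use without comment.
\begin{itemize}
\item[--] $|\mu|(U)$ is the supremum of $\mu(f)$ over cylindrical $f$ with $|f|\le 1$ and with support contained in $U$.
\item[--] For a compact subset of $U$ there is a cylindrical $h$ with $0\le h\le 1_U$ which equals $1$ on that subset.
If $1_U$ depends on $A$ then $h$ can be chosen to depend on $A$.
\end{itemize}

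Let $J\sub\Gamma$ and let $\sigma:J\to\Gamma$ be an injection. Then $y\circ\sigma\in B(J)$ for $y\in B$.
If $f$ depends on $J$, we put $f^\sigma(y)=f(y\circ\sigma)$. For $v\in B(J)$ we let $v^\sigma\in B(\sigma[J])$ be
the vector with $v^\sigma\circ\sigma=v$. All this applies also to functions on $B\times B$, the operations being
performed in both variables.

\section{Layers}

In Sections 3--6 we assume, aiming at a contradiction, that $\Gamma$ is uncountable, $L$ is a zero-dimensional compact
space, and $T:C(L)\to C(B)$ is a surjective isomorphism with $\|T\|=1$ and $\|T^{-1}\|=c$. Write
\[\nu_y=T^*\delta_y\quad (y\in B),\qquad \mu_z=(T^{-1})^*\delta_z\quad(z\in L).\]

We may assume that $L\sub B$. Indeed, the monomials $q$ of a fixed degree in the coordinates satisfy $\sum_q|q|\le 1$ on $B$.
Hence $z\mapsto(2^{-1-\deg q}c^{-1}\mu_z(q))_q$ embeds $L$ into the ball indexed by all monomials, and there are $|\Gamma|$ of them.
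We apply $T$ also to functions on $B$, by restricting them to $L$. Define $R:C(B\times B)\to C(B)$ by
\[Rf(y)=\int_L\int_B f(z,w)\de\mu_z(w)\de\nu_y(z),\]
and let $\rho_y=R^*\delta_y$. Clearly $\|R\|\le c$.

The next lemma is the only place where the uncountability of $\Gamma$ is used.
Part (a) is a standard application of elementary submodels, cf.\ \cite{Ku}.

\begin{lemma}\label{la:1}
There are pairwise disjoint nonempty countable sets $\Gamma_0,\Gamma_1,\ldots\sub\Gamma$ such that, writing
$\Delta_n=\Gamma_0\cup\dots\cup\Gamma_n$ and $\Delta=\bigcup_n\Gamma_n$, the following hold.
\begin{itemize}
\item[(a)] Let $A$ be $\Delta$ or some $\Delta_n$. Then $z|A\in L$ for $z\in L$, and the map $x\mapsto x|A$ sends
$\nu_y$ to $\nu_{y|A}$ and $\mu_z$ to $\mu_{z|A}$.
\item[(b)] Let $Q\in\{T,R\}$ and $n\ge 0$. Let $f,g$ be continuous, depend on a finite set $J\sub\Delta$ and satisfy
$\|Qf-g\|<\eta$. Call an injection $\sigma:J\to\Gamma$ good if it is the identity on $J\cap\Delta_n$ and
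$\|Qf^\sigma-g^\sigma\|<\eta$. Then
\begin{itemize}
\item[(b1)] for every $s\ge0$ there is a good $\sigma$ with $\sigma[J\cap\Gamma_j]\sub\Gamma_{j+s}$ for all $j>n$;
\item[(b2)] for every finite $E$ there is a good $\sigma$ with $\sigma[J\sm\Delta_n]\sub\Delta_n\sm E$.
\end{itemize}
\end{itemize}
\end{lemma}

\begin{proof}
Let $M_0\in M_1\in\dots$ be countable elementary submodels of a large $H(\theta)$ with $\Gamma,L,T\in M_0$, and put
$\Delta_n=\Gamma\cap M_n$.

(a) Let $M$ be $M_n$ or $\bigcup_nM_n$, and let $A=\Gamma\cap M$. Points of $B\cap M$ are supported by $A$.
By elementarity $B\cap M$ is dense in $B(A)$ and $L\cap M$ is dense in $\{z|A:z\in L\}$; in particular the latter set lies in $L$.
For $y\in B\cap M$ the measure $\nu_y$ is concentrated on $B(A)$, and by continuity this is so for all $y\in B(A)$.
If $f$ is a rational polynomial in the coordinates from $A$ then $Tf\in M$, so $Tf$ depends on $A$.
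Thus $\nu_y$ and $\nu_{y|A}$ have the same image, which is $\nu_{y|A}$. The argument for $\mu_z$ is the same.

(b) By approximation we can assume that $f,g$ are rational polynomials and that $\eta$ is rational.
Let $J\sub\Delta_{n+k}$ and enumerate $J\cap\Gamma_{n+i}$ as a tuple $a_i$. The set $G$ of all sequences
$(\sigma a_1,\dots,\sigma a_k)$ with $\sigma$ good belongs to $M_n$. Let $\exists^*x\,\psi(x)$ mean that for every
countable set there is a tuple $x$ disjoint from it and satisfying $\psi$. If $\psi$ has parameters in $M_j$ and is
satisfied by a tuple disjoint from $M_j$, then $\exists^*x\,\psi(x)$, for otherwise $M_j$ would contain a countable set
witnessing the contrary. Applying this to $a_k,\dots,a_1$ in turn, we get
\[\exists^*x_1\dots\exists^*x_k\ (x_1,\dots,x_k)\in G.\]
Now choose witnesses $x_1,\dots,x_k$ successively, using elementarity. For (b1) take $x_i\in M_{n+s+i}$ disjoint from
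$M_{n+s+i-1}$. For (b2) take $x_i\in M_n$ disjoint from $E\cap M_n$.
\end{proof}

By (a), the measures $\nu_y$ and $\mu_z$ define mutually inverse operators between $C(L\cap B(\Delta))$ and $C(B(\Delta))$,
of norms at most $1$ and $c$. {\em From now on we replace $\Gamma$ by $\Delta$ and $L$ by $L\cap B(\Delta)$.}
The conclusions of Lemma \ref{la:1} remain true and all our compacta become metrizable.
The usual formula for the variation of a disintegrated measure gives, for bounded Borel $\vf$,
\begin{equation}\label{var}
|\rho_y|(\vf)=\int_L\int_B\vf(z,w)\de|\mu_z|(w)\de|\nu_y|(z).
\end{equation}
By (a), if $f$ depends on $\Delta_n$ then so does $Tf$, respectively $Rf$.

We call the sets $\Gamma_j$ {\em layers}. Lemma \ref{la:1} stays valid if finitely many initial layers are merged into a
new $\Gamma_0$, and hence so does everything deduced from it.

A {\em base point} is any $p\in B(\Gamma_0)$ with $\|p\|<1$. An {\em increment} is a vector vanishing on $\Gamma_0$.
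An inequality $Qf(p+v)>a$ survives the restriction of $v$ to a large finite set, so in such inequalities we take $v$
finitely supported whenever convenient. A {\em shift by $s$} is an injection $\sigma$ defined on $\Gamma_0\cup J$, with $J$ finite,
which is the identity on $\Gamma_0$ and maps $J\cap\Gamma_j$ into $\Gamma_{j+s}$ for $j\ge1$.

\begin{lemma}\label{la:2}
Let $Q\in\{T,R\}$ and let $p$ be a base point. Below, functions are cylindrical and increments are finitely supported.
\begin{itemize}
\item[(i)] If $Qf(p+v)>a$ then for every $s$ there is a shift $\sigma$ by $s$, whose domain contains any prescribed finite set,
such that $Qf^\sigma(p+u+v^\sigma)>a$ for every increment $u\in B(\Delta_s)$ with $\|p\|+\|u\|+\|v\|\le1$.
\item[(ii)] If $Qf_i(p+v_i)>a$ for $i\le m$, and $\|p\|+\sum_i\|v_i\|\le1$, then there are shifts $\sigma_i$, whose ranges meet
pairwise disjoint groups of layers $\Gamma_j$, $j\ge1$, such that $Qf_i^{\sigma_i}(p+\sum_lv_l^{\sigma_l})>a$ for every $i\le m$.
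\end{itemize}
\end{lemma}

\begin{proof}
For (i) take a cylindrical $g$ with $\|Qf-g\|<\eta$, where $2\eta<Qf(p+v)-a$. Apply (b1) with $n=0$ and a sufficiently large $J$,
and note that $g^\sigma(p+u+v^\sigma)=g(p+v)$.

For (ii) apply (i) repeatedly, each time with $\Delta_s$ containing the ranges of the earlier shifts.
The earlier inequalities are unaffected, as their left sides depend on $\Delta_s$.
\end{proof}

\section{Small increments}

For $w\in B$ and $j\ge1$ we put, with the convention $0/0=0$,
\[r(w)=1-\|w|\Gamma_0\|,\qquad X_j(w)=\frac{\|w|\Gamma_j\|}{r(w)},\qquad X(w)=\sum_{j\ge1}X_j(w).\]
Then $0\le X\le1$ and $1-\|w\|=r(w)(1-X(w))$. The functions $X_j$ and $X$ are increasing limits of nonnegative cylindrical
functions, so they are lsc. If $\sigma$ is a shift by $s$ then $X_j(w\circ\sigma)\le X_{j+s}(w)$.
On $B\times B$ we treat $X_j$ and $X$ as functions of the second variable.

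\begin{lemma}\label{si:1}
If $r(y)>0$ then $|\rho_y|(X)\le 2cX(y)$.
\end{lemma}

\begin{proof}
Let $m\ge1$ be an integer with $mX(y)\le1$, and let $a<|\rho_y|(X)$. There is a cylindrical $f$ with $|f|\le X$ and $Rf(y)>a$.
Apply Lemma \ref{la:2}(ii) to $p=y|\Gamma_0$ and $m$ copies of $f$ and $y-p$. As $\sum_i|f^{\sigma_i}|\le X\le1$, we get $ma<c$.
Hence $|\rho_y|(X)\le c/m$ for every such $m$, and the assertion follows.
\end{proof}

\begin{lemma}\label{si:2}
Let $p$ be a base point and let $v_i$ be increments with $\|v_i\|\to0$. Then the images $\alpha_i$ of the measures
$|\nu_{p+v_i}|$ under $z\mapsto z|\Gamma_0$ are uniformly countably additive.
\end{lemma}

\begin{proof}
Otherwise, after passing to a subsequence, there are $a>0$ and disjoint open sets $U_i\sub B(\Gamma_0)$ with $\alpha_i(U_i)>a$.
Choose cylindrical $f_i$ with $|f_i|\le1$, vanishing unless $z|\Gamma_0\in U_i$, such that $Tf_i(p+v_i)>a$.
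Apply Lemma \ref{la:2}(ii) to more than $1/a$ sufficiently large indices. The functions $f_i^{\sigma_i}$ still vanish unless
$z|\Gamma_0\in U_i$. Their sum therefore has norm at most $1$, while its image under $T$ has norm greater than $1$, a contradiction.
\end{proof}

Say that a clopen set $D\sub L$ is {\em thin} if for all sufficiently large $s$ and all $x\in B(\Delta_s)$ with $\|x\|<1$,
\[|\nu_{x+u}|\big(D\sm B(\Delta_s)\big)\to0\quad\mbox{as }\|u\|\to0,\ u|\Delta_s=0.\]
Let $F\sub L$ be the complement of the union of all thin sets. Then $F$ is closed and, by compactness, a clopen set is thin if and
only if it misses $F$. Merging initial layers does not change $F$.

\begin{lemma}\label{si:3}
The set $F$ is nonempty. Moreover, if $p$ is a base point and $v$ ranges over increments then
\[|\nu_{p+v}|\big(L\sm(F\cup B(\Gamma_0))\big)\to0\quad\mbox{as }\|v\|\to0.\]
\end{lemma}

\begin{proof}
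Let $u\in B$ be nonzero and vanish on $\Delta_s$. Take a continuous $f:B\to[0,1]$ which vanishes on $B(\Delta_s)$ and has $f(u)=1$.
By Lemma \ref{la:1}(a), $T^{-1}f$ vanishes on $L\cap B(\Delta_s)$. Since $\nu_u(T^{-1}f)=1$, we get $|\nu_u|(L\sm B(\Delta_s))\ge1/c$.
So $L$ is not thin.

Suppose that the second assertion fails. Then there is $a>0$ such that for some finitely supported increments $v$ of arbitrarily small norm
we have $|\nu_{p+v}|(D)>a$, where $D=D_v$ is a thin set missing $B(\Gamma_0)$. We show by induction that for every $k\ge1$ there are
arbitrarily small increments $u$ with
\begin{equation}\label{ind}
|\nu_{p+u}|(L\sm B(\Gamma_0))>ka/2,
\end{equation}
which is absurd. The case $k=1$ is clear.

Assume the claim for $k$, and take a small $v$ and a set $D$ as above. Since $D$ is thin and open, there is $s$ such that $v\in B(\Delta_s)$ and
\[|\nu_y|(D)>a,\qquad|\nu_y|(D\sm B(\Delta_s))<a/2,\]
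whenever $y=p+v+u'$, where $u'$ is small enough and vanishes on $\Delta_s$. Take a sufficiently small $u$ satisfying (\ref{ind}), and a cylindrical $f$
vanishing on $B(\Gamma_0)$ with $|f|\le1$ and $Tf(p+u)>ka/2$. Lemma \ref{la:2}(i) gives a shift $\sigma$ by $s$ such that
$Tf^\sigma(y)>ka/2$ for $y=p+v+u^\sigma$. The function $f^\sigma$ vanishes on $B(\Delta_s)$. Therefore
\[|\nu_y|(L\sm B(\Gamma_0))\ge|\nu_y|(L\sm B(\Delta_s))+|\nu_y|(D\cap B(\Delta_s))>(k+1)a/2,\]
as required.
\end{proof}

\begin{lemma}\label{si:4}
Let $W\sub L$ be a clopen set meeting $F$. After merging initial layers, whose number can be taken arbitrarily large, $1_W$ depends on $\Gamma_0$
and there is $z_0$ with the following property. For every $N$ there is $z\in F\cap W$ such that $z|\Gamma_0=z_0$, $|\mu_z|(X)\le1/N$,
and $z|\Gamma_j\ne0$ for at least $N$ indices $j\ge1$.
\end{lemma}

\begin{proof}
The set $W$ is not thin. So after merging we may assume that $1_W$ depends on $\Gamma_0$, and that for some base point $p$ and $a>0$ there are
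arbitrarily small increments $v$ with $|\nu_{p+v}|(W\sm B(\Gamma_0))>a$. For such $v$ we have $Tf(p+v)>a$, where $f$ is cylindrical, $|f|\le1$, and
$f(z)=0$ whenever $z\in B(\Gamma_0)$ or $z|\Gamma_0\in L\sm W$.

Fix $N$ and $m\ge2N/a$. Applying Lemma \ref{la:2}(ii) to $m$ copies of $f$ and $v$, we get an arbitrarily small increment $u_N$ and $m$ disjoint groups of layers such that each set
\[O_i=\{z\in W: z\mbox{ does not vanish on the $i$-th group}\}\]
has $|\nu_{p+u_N}|$-measure greater than $a$. Integrating $\sum_i1_{O_i}$, we see that the points lying in at least $N$ of these sets form a set of
measure greater than $a/2$. Take $\|u_N\|<1/N$ small enough. By Lemma \ref{si:3}, Lemma \ref{si:1} and (\ref{var}), that set has a compact subset
$A_N\sub F$ of measure greater than $a/4$ on which $|\mu_z|(X)\le1/N$.

By Lemma \ref{si:2} the sets $\bigcup_{N\ge k}\{z|\Gamma_0:z\in A_N\}$ cannot decrease to the empty set as $k\to\infty$. Any $z_0$ in their intersection is as required.
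\end{proof}

\section{Rigidity of mass}

The next lemma says that $R$ cannot increase the relative mass of many layers at once by a fixed factor.
If it did, we could fill the room left at $y$ with copies of these layers and obtain points of norm greater than $1$.

\begin{lemma}\label{ri:1}
For every $\eps\in(0,1)$ there is $N=N(\eps)$ with the following property. Let $y\in B$, $0\le b<j_1<\dots<j_N$ and $t_1,\dots,t_N\in(0,1/N]$.
Let $f,h_1,\dots,h_N$ be cylindrical functions on $B\times B$ such that $|f|\le1$, $0\le h_l\le1$, $f$ depends on $\Delta_b$ and $h_l$ depends on $\Delta_{j_l}$.
Suppose that for every $l$
\begin{itemize}
\item[(i)] $\|y|\Gamma_{j_l}\|\le t_l(1-\|y\|)$;
\item[(ii)] $\|w|\Gamma_{j_l}\|>(1+\eps)\,t_l\,(1-\|w|\Delta_b\|)$ whenever $f(z,w)h_l(z,w)\ne0$.
\end{itemize}
Then $|R(fh_1\cdots h_l)(y)|\le\eps$ for some $l\in\{1,\dots,N\}$.
\end{lemma}

\begin{proof}
Choose $\lambda>0$ with $ce^{-\lambda\eps/3}<\eps/3$ and an integer $k>\lambda$ with $\lambda c/k<\eps/3$. Put $\eta=\eps/(36k)$ and
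$d=\lceil c/\eta\rceil$, and let $N\ge6k/\eps$ be a multiple of $2d^k$.

Write $P_l=h_1\cdots h_l$ and suppose that $|R(fP_l)(y)|>\eps$ for all $l$. We can assume that $y$ is finitely supported.
Fix a finite set on which $f$ and all $h_l$ depend, and let $J_0$ be its intersection with $\Delta_b$.

\medskip
{\em Construction.} Start with $y_0=y$, $f_0=f$ and $I_0=\{1,\dots,N\}$. For $i=1,\dots,k$ we define an interval $I_i\sub I_{i-1}$, a finitely supported
$y_i\in B$, and a cylindrical $f_i$ with $|f_i|\le1$.

The functions $P_l$ decrease, so the sequence $l\mapsto R(f_{i-1}P_l)(y_{i-1})$ has variation at most $c$. Hence its oscillation is at most $\eta$ on some
interval $I_i\sub I_{i-1}$ of size $|I_{i-1}|/d\ge2$. Let $l_i=\min I_i$ and, during this step, write
\[j=j_{l_i+1},\qquad h=h_{l_i+1},\qquad m_i=\lfloor1/(kt_{l_i+1})\rfloor.\]
The earlier steps will have ensured that $f_{i-1}$ depends on $\Delta_{j-1}$ and that $y_{i-1}-y$ is supported by $\Delta_{j-1}$.

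Take a finite $J\sub\Delta_j$ containing $J_0$, on which $f,f_{i-1},P_{l_i}$ and $h$ depend, and a continuous $g$ depending on $J$ such that
$\|R(f_{i-1}P_{l_i}h)-g\|<\eta$. By Lemma \ref{la:1}(b2) with $n=j-1$ there are good injections $\sigma_1,\dots,\sigma_{m_i}$ for which the sets
$A_{i,q}=\sigma_q[J\cap\Gamma_j]\sub\Delta_{j-1}$ are pairwise disjoint and avoid any given finite set. We make them avoid
\begin{itemize}
\item[--] the support of $y$, the set $J$, and all the sets $J$ and $A_{i',q}$ from earlier steps;
\item[--] the coordinates of fixed cylindrical $\eta$-approximations to the functions $R(f_{i'}P_l)$, for $i'<i$ and $l\le N$.
\end{itemize}
Put
\[y_i=y_{i-1}+\sum_{q\le m_i}\big(y|(J\cap\Gamma_j)\big)^{\sigma_q},\qquad \bar h_i=\frac1{m_i}\sum_{q\le m_i}h^{\sigma_q},\]
\[f_i=f_{i-1}\cdot\Big(1-\frac\lambda k(1-\bar h_i)\Big).\]
By (i) we have $\|y_i-y_{i-1}\|\le(1-\|y\|)/k$, so $y_i\in B$.

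\medskip
{\em An upper estimate.} Let $f(z,w)\ne0$. Suppose that $h^{\sigma_q}(z,w)\neq0$ for one of the functions from step $i$. Apply (ii) to
$(z\circ\sigma_q,w\circ\sigma_q)$, with the coordinates in $\Delta_b\sm J_0$ replaced by zeros. This gives
\[\|w|A_{i,q}\|>(1+\eps)\,t_{l_i+1}(1-\|w|J_0\|).\]
The sets $A_{i,q}$ and $J_0$ are pairwise disjoint, so $\sum_im_it_{l_i+1}\bar h_i(z,w)\le1/(1+\eps)\le1-\eps/2$.
Since $m_it_{l_i+1}\ge1/k-1/N$, it follows that $\frac1k\sum_i\bar h_i(z,w)\le1-\eps/3$. Consequently
\begin{equation}\label{up}
\|f_k\|\le e^{-\lambda\eps/3}<\eps/(3c).
\end{equation}

\medskip
{\em A lower estimate.} Let $\rho=\rho_{y_k}$. By the choice of the sets $A_{i,q}$, for all $i$ and $l$,
\[|\rho(f_{i-1}P_l)-R(f_{i-1}P_l)(y_{i-1})|\le2\eta.\]
Moreover $g^{\sigma_q}(y_k)=g(y_{i-1})$ for the objects of step $i$, which yields
\[|\rho(f_{i-1}P_{l_i}\bar h_i)-R(f_{i-1}P_{l_i+1})(y_{i-1})|\le2\eta.\]
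Put $l_{k+1}=l_k$ and $D_i=P_{l_i}-P_{l_{i+1}}\ge0$. The numbers $l_i$, $l_i+1$ and $l_{i+1}$ lie in $I_i$, so
\[|\rho(f_{i-1}D_i)|\le5\eta,\qquad|\rho((f_i-f_{i-1})P_{l_i})|\le5\eta.\]
We have $|f_i-f_{i-1}|\le\lambda/k$, $\sum_iD_i\le1$, and
\[f_iP_{l_{i+1}}-f_{i-1}P_{l_i}=(f_i-f_{i-1})P_{l_i}-f_{i-1}D_i-(f_i-f_{i-1})D_i.\]
Integrating and summing over $i$ we obtain
\[|\rho(f_kP_{l_k})|\ge|\rho(fP_{l_1})|-10k\eta-\lambda c/k>\eps-12k\eta-\eps/3=\eps/3,\]
which contradicts (\ref{up}).
\end{proof}

Near a fixed base point this approximate statement implies an exact one. It is essential that the first inequality in the
following definition has no margin. For $y\in B$ and a set $J$ of $n$ positive integers consider the open set
\[E(y,J)=\Big\{w\in B:\ X(w)>X(y),\ \ X_j(w)>\big(1-\tfrac1n\big)X_j(y)\mbox{ for }j\in J\Big\}.\]

\begin{proposition}\label{ri:2}
Let $p$ be a base point and let $a>0$. For all sufficiently large $n$, if $y|\Gamma_0=p$, $X(y)\le1/n$ and $|J|=n$ then
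$|\rho_y|(B\times E(y,J))\le a$.
\end{proposition}

\begin{proof}
An {\em $n$-test} for an increment $v$ consists of a set $J$ of $n$ positive integers and, for $j\in J$, numbers $t_j\in(0,2/n]$ and cylindrical
functions $h_j:B\times B\to[0,1]$ depending on $\Delta_j$, such that
\[X_j(p+v)\le t_j,\qquad h_j(z,w)\ne0\ \Longrightarrow\ X_j(w)>(1-1/n)t_j.\]
A point {\em passes} the test if all the functions $h_j$ equal $1$ at it. A shift $\sigma$ with a large enough domain turns an $n$-test for $v$ into an $n$-test for $v^\sigma$.

Suppose that the assertion fails for $n,y,J$. For a small $\delta\in(0,1/n)$ put $t_j=X_j(y)+\delta$. The open set where $X>X(y)+\delta$ and
$X_j>(1-1/n)t_j$ for $j\in J$ still has measure greater than $a$. So we can find a finitely supported increment $v$ with $\xi:=X(p+v)\le1/n$,
an $n$-test for $v$, and a cylindrical $f$ with $|f|\le1$, such that $Rf(p+v)>a$ and
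\[f(z,w)\ne0\ \Longrightarrow\ X(w)>\xi+\delta\mbox{ and $(z,w)$ passes the test}.\]
In particular $\xi+\delta<1$.

Assume that this happens for infinitely many $n$, and fix $k>2c/a$. Choose such objects $v_i,f_i,\xi_i,\delta_i$ successively for
$2k\le n_1<\dots<n_k$. Writing $\eps_i=\min(\delta_i,a/(2k))$, we take $n_{i+1}\ge4N(\eps_i)$ so large that
\begin{equation}\label{gap}
(1-1/n_{i+1})(1-\xi_i-k/n_{i+1})\ge(1+\eps_i)(1-\xi_i-\delta_i).
\end{equation}

By downward induction on $i$ we construct a finitely supported increment $u_i$ with $X(p+u_i)=\xi_i+\dots+\xi_k\le1/2$, and a cylindrical $\vf_i$ with
$|\vf_i|\le1$, such that
\begin{itemize}
\item[(1)] $R\vf_i(p+u_i)>(k-i+1)a/2$;
\item[(2)] there are $n_l$-tests for $u_i$, $l=i,\dots,k$, each index set lying above the preceding one, such that every point at which $\vf_i\ne0$ passes one of them.
\end{itemize}
For $i=1$, condition (1) contradicts $\|R\|\le c$.

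Let $u_k=v_k$ and $\vf_k=f_k$. Given $u_{i+1}$ and $\vf_{i+1}$, choose $s$ above the index set of the test for $v_i$, such that $v_i\in B(\Delta_s)$ and $f_i$ depends on $\Delta_s$.
By Lemma \ref{la:2}(i) there is a shift $\sigma$ by $s$ such that, for $u_i=v_i+u_{i+1}^\sigma$ and $y=p+u_i$,
\[R\vf_{i+1}^\sigma(y)>(k-i)a/2.\]
We also have $Rf_i(y)=Rf_i(p+v_i)>a$. The test for $v_i$ and the shifted tests for $u_{i+1}$ are tests for $u_i$.

We now modify $f_i$ so that it vanishes wherever $\vf_{i+1}^\sigma$ does not. Put $\psi_i=f_i$. For $l=i+1,\dots,k$ we define $\psi_l=\psi_{l-1}(1-P)$,
where $P$ is the product of an initial segment of the functions forming the $l$-th test, chosen so that
\begin{equation}\label{cut}
|R(\psi_{l-1}P)(y)|\le\eps_i.
\end{equation}
To see that $P$ exists, we check the hypotheses of Lemma \ref{ri:1}. The function $\psi_{l-1}$ depends on $\Delta_b$ for some $b\ge s$ lying below the index set of the $l$-th test $(t_j,h_j)_j$.
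Let $t_j'=t_j/(1-X(y))$. Then $t'_j\le1/N(\eps_i)$ and $\|y|\Gamma_j\|\le t_j'(1-\|y\|)$. If $\psi_{l-1}(z,w)\ne0$ then $f_i(z,w|\Delta_s)\ne0$, and so
\[1-\|w|\Delta_b\|\le(1-\xi_i-\delta_i)\,r(w).\]
If moreover $h_j(z,w)\ne0$ then, by (\ref{gap}),
\[\|w|\Gamma_j\|>(1-1/n_l)(1-X(y))\,t_j'\,r(w)\ge(1+\eps_i)\,t_j'\,(1-\|w|\Delta_b\|).\]
Thus Lemma \ref{ri:1} gives (\ref{cut}).

The function $\psi_k$ vanishes at every point that passes one of the shifted tests, and $R\psi_k(y)>a-k\eps_i\ge a/2$.
Hence $\vf_i=\psi_k+\vf_{i+1}^\sigma$ is as required.
\end{proof}

\section{Isomorphisms}

Throughout this section $\eta=1/100$. We first pass to a part of $F$ on which the measures $\mu_z$ are, on a fixed open set, nearly positive up to a fixed change of sign.

\begin{lemma}\label{is:1}
There are a clopen $W\sub L$ meeting $F$, an open $U\sub B$, a cylindrical $g$ with $|g|\le1$, and constants $a>0$, $m\ge1/2$ with the following property.
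Let $\lambda_z$ be the restriction of $|\mu_z|/m$ to $U$. Then for every $z\in F\cap W$
\begin{itemize}
\item[(i)] $1-\eta<\lambda_z(B)\le1$, and $\mu_z(gh)\ge m(\lambda_z(h)-\eta)$ for Borel $h:B\to[0,1]$;
\item[(ii)] there is a Borel set $G_z$ with $\lambda_z(B\sm G_z)<\eta$, such that $|\nu_y(V)|>a$ whenever $y\in G_z$ and $V$ is a Borel set with $z\in V\sub W$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $a=1/(4c)$ and $\beta=a\eta/2$. Let
\[S=\sup_{z\in F}\int|\nu_y|(L\sm\{z\})\de|\mu_z|(y)\le c.\]
For some $z\in F$ and some clopen $W_1\ni z$ we have $\int|\nu_y|(L\sm W_1)\de|\mu_z|(y)>S-\beta$. The left side is lsc in $z$, so the inequality holds on a clopen set
$W_2\sub W_1$ meeting $F$. Therefore
\begin{equation}\label{atom}
\int|\nu_y|(W_1\sm\{z\})\de|\mu_z|(y)<\beta\quad\mbox{for }z\in F\cap W_2.
\end{equation}
Let $U=\{y:|\nu_y(W_1)|>2a\}$ and $m=\sup\{|\mu_z|(U):z\in F\cap W_2\}$. For $z\in W_1$ we have $\int\nu_y(W_1)\de\mu_z(y)=1$, whence $m\ge1/2$.
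Choose a cylindrical $g$ with $|g|\le1_U$ and a clopen $W\sub W_2$ meeting $F$, such that $\mu_z(g)>(1-\eta)m$ for $z\in W$.

For $z\in F\cap W$ the measure $m\lambda_z-g\mu_z$ is nonnegative and has mass less than $m\eta$, and (i) follows.
By (\ref{atom}), the set $G_z=\{y\in U:|\nu_y|(W_1\sm\{z\})\le a\}$ satisfies (ii).
\end{proof}

We fix these objects and apply Lemma \ref{si:4} to $W$, merging so many layers that $g$ also depends on $\Gamma_0$. Put
\[Z=\{z\in L:z|\Gamma_0=z_0\}\sub W,\qquad\tau(z)=\min\{t\ge0:\lambda_z(X>t)\le1/2\}.\]
For every open $O\sub B$ the function $z\mapsto\lambda_z(O)$ is lsc on $L$, and hence so is $\tau$.
Note that $|\mu_z|(X)\le1/N$ implies $\tau(z)\le4/N$.

The next lemma says that, for a typical $y$, there are many layers on which most other points have almost as much relative mass as $y$.
Given $n$, a finite set $I$ of positive integers and $t=(t_j)_{j\in I}$, consider the open set
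\[O_t=\{y\in B:\ X_j(y)\le t_j\mbox{ for fewer than $n$ indices }j\in I\}.\]

\begin{lemma}\label{is:2}
Let $n\ge2$. The following holds for all sufficiently large $N$. Suppose that $z\in F\cap Z$, $\tau(z)\le4/N$, and $I$ is a set of $N$ positive integers such that
$z|\Gamma_j\ne0$ for $j\in I$. Then there is a rational vector $t=(t_j)_{j\in I}$ such that
\begin{itemize}
\item[(i)] $\lambda_z\big(X_j>(1-1/n)t_j\mbox{ for all }j\in J\big)>1-4\eta$ for every $J\sub I$ of size $n$;
\item[(ii)] $\lambda_z(O_t)\le3\eta$.
\end{itemize}
Moreover, $X_j(y)>0$ for $y\in G_z$ and $j\in I$.
\end{lemma}

\begin{proof}
Let $V_j=\{z'\in L:z'|\Delta_j=z|\Delta_j\}\sub W$. For $y\in G_z$ and $j\in I$ we have $|\nu_y(V_j)|>a$. So $\nu_{y|\Delta_j}$ has an atom at the point $z|\Delta_j$,
which lies outside $B(\Delta_{j-1})$. By Lemma \ref{la:1}(a), $y|\Gamma_j\ne0$. This proves the last assertion.

There is $y\in G_z$ with $X(y)\le4/N$. As $|\nu_y(\{z\})|>a$, Lemma \ref{si:1} and (\ref{var}) give $\lambda_z(X)\le16c/(aN)$. Hence, for $d=16c/(a\eta N)$, the set
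$G=G_z\cap\{X\le d\}$ satisfies $\lambda_z(G)>1-3\eta$.

Put $q=\eta/n$. For $j\in I$ choose $s_j\in(0,d]$ and a rational $t_j$ such that
\[\lambda_z(G\cap\{X_j<s_j\})\le q\le\lambda_z(G\cap\{X_j\le s_j\}),\]
\[(1+1/n)s_j<t_j<s_j/(1-1/n).\]
Then (i) holds.

Suppose that $\lambda_z(O_t)>3\eta$. Let $\eps=\min(1/(2n),a\eta/2)$, and let $k=N(\eps)$ be given by Lemma \ref{ri:1}. By averaging, there is $y\in G$ such that
$I'=\{j\in I:X_j(y)\le s_j\}$ has at least $qN$ elements. We have
\[\sum_{j\in I'}\lambda_z(O_t\cap\{X_j\le t_j\})\le n,\]
so for large $N$ the $k$ smallest terms add up to less than $\eta$. Let $j_1<\dots<j_k$ be their indices. The set where $X_{j_l}>t_{j_l}$ for all $l\le k$ has measure greater than $2\eta$.
Choose cylindrical $e_l:B\to[0,1]$, depending on $\Delta_{j_l}$ and vanishing unless $X_{j_l}>t_{j_l}$, such that $\lambda_z(e_1\cdots e_k)>2\eta$.

The function $z'\mapsto\mu_{z'}(ge_1\cdots e_l)$ is constant on $V_{j_l}$, and by Lemma \ref{is:1}(i) its value there exceeds $\eta/2$. Its integral over $V_{j_l}$ with respect to
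$\nu_y$ thus exceeds $\eps$ in absolute value. Take cylindrical $u_l:B\to[0,1]$, depending on $\Delta_{j_l}$, equal to $1$ on $V_{j_l}$, and close enough to $1_{V_{j_l}}$ in $L_1(|\nu_y|)$.
For $f(z',w)=g(w)$ and $h_l(z',w)=u_l(z')e_l(w)$ we get
\[|R(fh_1\cdots h_l)(y)|>\eps\quad\mbox{for all }l\le k.\]

On the other hand, let $t_l'=s_{j_l}/(1-d)$. Since $X(y)\le d$, we have $\|y|\Gamma_{j_l}\|\le t_l'(1-\|y\|)$. If $h_l(z',w)\ne0$ then
$\|w|\Gamma_{j_l}\|>(1+1/n)(1-d)\,t_l'\,r(w)$. As $d\to0$ when $N\to\infty$, for large $N$ this contradicts Lemma \ref{ri:1} with $b=0$.
\end{proof}

\begin{theorem}\label{main}
If $H$ is a nonseparable Hilbert space then $C(B_H)$ is not isomorphic to $C(L)$ for any zero-dimensional compact space $L$.
\end{theorem}

\begin{proof}
Suppose otherwise and keep the notation introduced above. We construct points that violate Proposition \ref{ri:2}.

\medskip
{\em Step 1: a clopen set.} Fix $n\ge2$, and take $N\ge4n$ large enough for Lemma \ref{is:2}. Fix a metric on $B(\Gamma_0)$, the same for all $n$.
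By Lemma \ref{si:4} there are a set $I$ of $N$ positive integers and a clopen $C'\sub W$ such that
\begin{itemize}
\item[--] for every $z\in C'$ we have ${\rm dist}(z|\Gamma_0,z_0)<1/n$, and $z|\Gamma_j\ne0$ for $j\in I$;
\item[--] the compact set $Z'=\{z\in C'\cap F\cap Z:\tau(z)\le4/N\}$ is nonempty.
\end{itemize}
By the Baire category theorem, the countably many lsc functions $Z'\ni z\mapsto\lambda_z(O_t)$, with $t$ rational, have a common point of continuity.
Let $t$ be given by Lemma \ref{is:2} at that point. Condition (i) of that lemma is open in $z$. So the point has a clopen neighbourhood $C_n\sub C'$ such that
\ref{is:2}(i) holds for all $z\in C_n$, and $\lambda_z(O_t)<4\eta$ for all $z\in C_n\cap Z'$.

\medskip
{\em Step 2: an extremal point.} Let $z_n$ minimize $\tau$ on $C_n\cap F\cap Z$. Then $z_n\in Z'$. Hence there is a compact set
\[Y_n\sub\{y\in G_{z_n}\sm O_t:\ X(y)\le\tau(z_n)\}\]
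with $\lambda_{z_n}(Y_n)>1/2-6\eta$. Let $Q_n=\{y|\Gamma_0:y\in Y_n\}$. Since $z_n|\Gamma_0=z_0$ and $g$ depends on $\Gamma_0$, Lemmas \ref{la:1}(a) and \ref{is:1}(i) give
\[|\mu_{z_0}|(Q_n)\ge\mu_{z_0}(g1_{Q_n})\ge m(\lambda_{z_n}(Y_n)-\eta)>1/5.\]
The measure $|\mu_{z_0}|$ is finite and independent of $n$, so some $p$ belongs to $Q_n$ for infinitely many $n$. From now on we consider only such $n$.

\medskip
{\em Step 3: moving inwards.} Take $y\in Y_n$ with $y|\Gamma_0=p$. By Lemma \ref{is:2} we have $X(y)>0$; in particular $p$ is a base point.
As $y\in G_{z_n}$, we have $|\nu_y(C_n)|>a$. The function $y'\mapsto\nu_{y'}(C_n)$ is continuous, because $C_n$ is clopen. So for some $\theta\in(0,1)$ the point
$y_n=p+\theta(y-p)$ satisfies
\[|\nu_{y_n}(C_n)|>a,\qquad X(y_n)<\tau(z_n)\le1/n.\]
Since $y\notin O_t$, there is $J_n\sub I$ of size $n$ such that $X_j(y_n)\le t_j$ for $j\in J_n$.

Let $z\in C_n\cap F\cap Z$. By minimality $\tau(z)>X(y_n)$, that is, $\lambda_z(X>X(y_n))>1/2$. Together with \ref{is:2}(i) and $\lambda_z(B)\le1$ this yields
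\[|\mu_z|(E(y_n,J_n))\ge m(1/2-4\eta)>1/5.\]
Finally, $\|y_n-p\|\to0$. The set $C_n$ misses $B(\Gamma_0)$, so $|\nu_{y_n}|(C_n\sm F)\to0$ by Lemma \ref{si:3}. The punctured $1/n$-neighbourhoods of $z_0$ decrease to the empty set,
so $|\nu_{y_n}|(C_n\sm Z)\to0$ by Lemma \ref{si:2}. Hence $|\nu_{y_n}|(C_n\cap F\cap Z)>a/2$ for large $n$. By (\ref{var}),
\[|\rho_{y_n}|(B\times E(y_n,J_n))>a/10\]
for infinitely many $n$. This contradicts Proposition \ref{ri:2}.
\end{proof}

\section{An equivalent norm}

We now show that Theorem \ref{main} depends on the shape of the ball. Covering a compact set by a zero-dimensional space with an averaging operator is a known
device, see \cite{Pe68} and \cite{AA}. The additional idea is to define a ball which contains a copy of its own cover. Balls of equivalent norms not
homeomorphic to $B_H$ were found earlier in \cite{Av07}.

\begin{theorem}\label{renorm}
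Every infinite-dimensional Hilbert space has an equivalent norm whose closed unit ball $K$, with the weak topology, satisfies $C(K)\simeq C(L)$ for some zero-dimensional compact $L$.
\end{theorem}

\begin{proof}
By Miljutin's lemma (see \cite{Pe68}) there are a zero-dimensional compact metric space $D$, a continuous surjection $\pi:D\to[-1,1]$, and probability measures $m_t$ on $\pi^{-1}(t)$
which depend continuously on $t$. Collapsing $\pi^{-1}(0)$ to a point, we may assume that $D\sub2^{\mathbb N}$ and that $\pi^{-1}(0)$ consists of the zero sequence $\mathbf0$.
Let $\Sigma$ be the set of those finite initial segments of elements of $D$ which contain the digit $1$. For $s\in\Sigma$ let $d_s$ minimize $|\pi|$ among the elements of $D$ extending $s$;
then $\pi(d_s)\ne0$. For $n\ge1$ put
\[k_n=1+\sum\{2/\pi(d_s)^2:s\in\Sigma,\ |s|\le n\},\]
and choose $\eps_n>0$ with $\sum_n(k_n+1)\eps_n<1$.

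\medskip
{\em The ball.} Let $\Lambda_0$ be a set whose size is the density of the given Hilbert space, with a distinguished element $*$. Define pairwise disjoint sets
\[\Lambda_n=\{o_n\}\cup\{(\lambda,s):s\in\Sigma,\ |s|\le n,\ \lambda\in\Lambda_{n-|s|}\}\qquad(n\ge1),\]
where $o_n$ is a new symbol, and let $\Lambda=\bigcup_{n\ge0}\Lambda_n$. For $x\in[-1,1]^\Lambda$ and $\alpha\in\Lambda_n$, $n\ge1$, write
\[u_\alpha(x)=(|x_\alpha|+|x_*|-1)^+/\eps_n.\]
For $A\sub\Lambda\sm\Lambda_0$ let $A_\lambda=\{s:(\lambda,s)\in A\}$ and $x^A_\lambda=\sup\{|\pi(d_s)|:s\in A_\lambda\}$, where $\sup\emptyset=0$.
We make two definitions simultaneously.
\begin{itemize}
\item[--] $A$ is {\em admissible} if every $A_\lambda$ is a chain and $x^A\in K$.
\item[--] $K$ consists of those $x\in[-1,1]^\Lambda$ for which $\sum_\lambda x_\lambda^2\le2$, $u_\alpha(x)\le1$ for all $\alpha$, and
$\sum_{\alpha\in A}u_\alpha(x)\le|A|-1$ for every nonempty finite inadmissible $A$.
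\end{itemize}
This is a legitimate recursion. If $x$ is supported by $\bigcup_{i\le n}\Lambda_i$, then only sets $A$ contained in that union impose a further condition on $x$, and for these
$x^A$ is supported by $\bigcup_{i<n}\Lambda_i$.

The set $K$ is convex, bounded in $\ell_2(\Lambda)$, and pointwise closed. It is solid: $x\in K$ and $|x'|\le|x|$ imply $x'\in K$. It contains the Hilbert ball of radius $1/2$.
So $K$ is the ball of an equivalent norm on $\ell_2(\Lambda)$, and its weak topology is the pointwise one.

A set is admissible if and only if all its finite subsets are. Hence the admissible sets form a compact subspace $\mathcal A$ of $2^{\Lambda\sm\Lambda_0}$.
Note that $|A\cap\Lambda_n|\le k_n$ for $A\in\mathcal A$. Put
\[L_0=\{z\in D^\Lambda:(\pi(z_\lambda))_\lambda\in K\},\qquad L=L_0\times2^{\mathbb N}.\]

\medskip
{\em $C(K)$ is complemented in $C(L)$.} The product measure $\bigotimes_\lambda m_{x_\lambda}$ depends continuously on $x\in K$ and lives on the fiber of $L_0$ over $x$.
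This gives an averaging operator $C(L_0)\to C(K)$, and $L_0$ is a retract of $L$.

\medskip
{\em $C(L)$ is complemented in $C(\mathcal A)$.} The continuous map
\[(z,b)\mapsto\{(\lambda,s):s\in\Sigma,\ z_\lambda\mbox{ extends }s\}\cup\{o_n:b_n=1\}\]
takes $L$ into $\mathcal A$. We define a continuous left inverse. Given $A\in\mathcal A$, read off $b$ from the symbols $o_n$. For each $\lambda$ consider the chain of those $s\in A_\lambda$
all of whose initial segments from $\Sigma$ belong to $A_\lambda$. Let $z_\lambda=\mathbf0$ if this chain is empty, let $z_\lambda=d_s$ if it has a last element $s$, and let $z_\lambda$ be its union otherwise.
Each digit of $z_\lambda$ is a locally constant function of $A$. Also $|\pi(z_\lambda)|\le x_\lambda^A$, so $z\in L_0$.

\medskip
{\em $C(\mathcal A)$ is complemented in $C(K)$.} For $A\in\mathcal A$ let $e(A)$ be the vector equal to $1$ at $*$, to $\eps_n$ on $A\cap\Lambda_n$, and to $0$ elsewhere.
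Then $u_\alpha(e(A))=1_A(\alpha)$, so $e$ embeds $\mathcal A$ into $K$.

For $x\in K$ the set $\bigcup_{n\ge1}\{\alpha\in\Lambda_n:u_\alpha(x)>1-\eps_n\}$ is admissible. Otherwise it contains a minimal inadmissible set $A$, which is finite and satisfies
$|A\cap\Lambda_n|\le k_n+1$. But then
\[\sum_{\alpha\in A}u_\alpha(x)>|A|-\sum_n(k_n+1)\eps_n>|A|-1.\]
Form a random set by including each $\alpha\in\Lambda_n$, $n\ge 1$, independently with probability $(1-(1-u_\alpha(x))/\eps_n)^+$. Its distribution is a measure on $\mathcal A$ which depends
continuously on $x$ and equals $\delta_A$ for $x=e(A)$. This gives an extension operator $C(\mathcal A)\to C(K)$.

\medskip
Thus each of $C(K)$ and $C(L)$ is isomorphic to a complemented subspace of the other. Since $L$ has $2^{\mathbb N}$ as a factor, $C(L)\simeq c_0(C(L))$.
Pe\l czy\'nski's decomposition method \cite{AlK} gives $C(K)\simeq C(L)$.
\end{proof}

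\section{Remarks and questions}

Let $A(\kappa)$ be the one-point compactification of a discrete space of size $\kappa$. The balls of the spaces $\ell_p(\kappa)$, $1<p<\infty$, are homeomorphic to $B(\kappa)$.
The space $P(A(\kappa))$ of probability measures on $A(\kappa)$ can be identified with the positive part of $B(\kappa)$, which is homeomorphic to $B(\kappa)$ by a recent theorem of
Avil\'es \cite{Av26}. So Theorem \ref{main} gives the following.

\begin{corollary}
Let $\kappa$ be uncountable, and let $K$ be $P(A(\kappa))$ or the ball of $\ell_p(\kappa)$, $1<p<\infty$. If $C(L)\simeq C(K)$ then $L$ contains a nondegenerate continuum.
In particular, $C(B(\kappa))$ is not isomorphic to $C(A(\kappa)^{\mathbb N})$.
\end{corollary}

The last assertion answers the first part of \cite[Problem 8]{AK10}. Theorems \ref{main} and \ref{renorm} together give one more consequence.

\begin{corollary}
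Every nonseparable Hilbert space carries two equivalent norms whose balls, in the weak topology, have nonisomorphic spaces of continuous functions.
\end{corollary}

Our argument needs clopen sets, and it uses the fact that the room left at a point is a single number. It therefore leaves open the following questions, the second of which comes from \cite{AK10}.

\begin{problem}
Let $H$ be a nonseparable Hilbert space. Can $C(B_H)$ be isomorphic to $C(L)$ with $L$ finite-dimensional? Can $C(B_H^n)$, where $2\le n\le\omega$, be isomorphic to $C(L)$ with $L$ zero-dimensional?
\end{problem}

\end{document}
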